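\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\E}{\mathbb{E}}

\title{Fully Dynamic Spanners of Optimal Size\\ with Constant Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subgraph is an \emph{$\alpha$-spanner} if it stretches no distance by more than a factor of $\alpha$. We study how quickly a spanner can be repaired after each edge insertion or deletion. For every fixed integer $k\ge2$, we show how to maintain:
\begin{itemize}
\item a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges in $O(1)$ worst-case update time, against an oblivious adversary, or
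\item a $\frac{4^k-1}{3}$-spanner with $\tilde O(n^{1+1/k})$ edges in polylogarithmic worst-case update time, against an adaptive adversary.
\end{itemize}
Both algorithms are randomized and succeed with high probability. The first is optimal in time and, under the girth conjecture, in size. It improves on the update times $\tilde O(n^{3/4})$ and $\tilde O(n^{5/9})$ of Bodwin and Krinninger for stretch $3$ and $5$. It also removes all logarithmic factors, in both time and size, from the later algorithm of Bernstein, Forster and Henzinger. The second appears to be the first algorithm against an adaptive adversary that combines constant stretch, size $n^{2-\Omega(1)}$ and polylogarithmic update time, even amortized.
\end{abstract}

\tableofcontents

\section{Introduction}

Spanners, introduced by Peleg and Sch\"affer~\cite{PS89}, are sparse subgraphs that approximate the metric of a graph. Every $n$-node graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, and a greedy algorithm finds one~\cite{ADD}. No asymptotically smaller bound is possible for $k\in\{2,3,5\}$~\cite{Wen91}, and the girth conjecture of Erd\H{o}s says the same for every $k$.

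In the \emph{fully dynamic} problem, edges are inserted and deleted, and a spanner must be available after each update. The first algorithm, by Ausiello et al.~\cite{AFI06}, handled stretch $3$ and $5$ in amortized time proportional to the maximum degree. Baswana, Khurana and Sarkar~\cite{BKS12} reached expected amortized time $O(1)^k$ for stretch $2k-1$, with a polylogarithmic loss in size. A single update in these algorithms can take linear time.

Bodwin and Krinninger~\cite{BK16} gave the first sublinear \emph{worst-case} bounds: $\tilde O(n^{3/4})$ for a $3$-spanner of size $\tilde O(n^{3/2})$, $\tilde O(n^{5/9})$ for a $5$-spanner of size $\tilde O(n^{4/3})$, and $\tilde O(n^{1/2})$ for a $5$-spanner of size $\tilde O(n^{3/2})$. The best published bound that we know of is due to Bernstein, Forster and Henzinger~\cite{BFH21}. They maintain a $(2k-1)$-spanner with $O(n^{1+1/k}\log^7n\log\log n)$ edges in time $O(1)^k\log^3n$ per update, with high probability. Their method runs copies of a data structure, each of which is up to date with constant probability. It therefore needs $\Omega(\log n)$ copies, and pays for them in both time and size.

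We show that for fixed $k$ neither cost is necessary.

\subsection{Our results}

Let $k\ge 2$ be a constant. For an unweighted graph that is initially empty, we can maintain:
\begin{itemize}
\item a $(2k-1)$-spanner of size $O(n^{1+1/k})$ with worst-case update time $O(1)$, where the time bound always holds, and stretch and size hold with high probability (Theorem~\ref{thm:main});
\item the same, where stretch and size always hold, and the time bound holds for each update with high probability (Theorem~\ref{thm:lv});
\item a $\frac{4^k-1}3$-spanner of size $\tilde O(n^{1+1/k})$ with worst-case update time $\polylog n$ against an adaptive adversary (Theorem~\ref{thm:adaptive}).
\end{itemize}
The spanners are stored explicitly, so the update time also bounds the number of spanner edges that change.

Like \cite{BKS12,BK16,BFH21}, the first two results assume an \emph{oblivious} adversary, whose updates do not depend on the algorithm's random choices. To our knowledge, size $O(n^{1+1/k})$ with constant update time was not known in the fully dynamic setting even with amortization, and even for $k=2$.

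In the third result the adversary may inspect the entire state of the algorithm. For $k=2$ it gives a $5$-spanner of size $\tilde O(n^{3/2})$. This is the third tradeoff of~\cite{BK16}, with the time reduced from $\tilde O(\sqrt n)$ to $\polylog n$ and the assumption on the adversary removed.

Two questions remain open. We do not achieve stretch $2k-1$ against an adaptive adversary. Also, our hidden constants grow at least exponentially with $k$, and we claim nothing for non-constant $k$.

\subsection{Technical Contributions}

We start from the clustering approach of Baswana and Sen~\cite{BS07}. If many neighbors of a node $v$ have paths of length $i$ to a common center $c$, then $v$ needs an edge to only one of them. Following~\cite{BKS12}, one can choose these paths at random, after setting aside edges that lead to frequent centers. A deletion then causes constant \emph{expected} repair work. If that work is done at constant speed, however, the adversary can keep a chosen node under repair for a constant fraction of the time. We use three ideas to get past this.

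The first is a scheduling lemma. Repair work is filed under the center that it concerns, and the centers are served in round-robin order. We show that constant speed keeps the \emph{number} of centers with unfinished work below $n^\delta$, although the \emph{amount} of unfinished work may be large.

The second is to make a given edge unlikely to depend on one of these few centers. Centers receive one of $F=n^{\Omega(1)}$ colors, and each node $v$ asks its neighbors for centers of one secret color. Grossman and Parter~\cite{GP17} use a related partition for $3$-spanners. We pad the repair work so that its schedule is independent of the secret colors. An edge is then unspanned with polynomially small probability, and a constant number of copies suffices. A difficulty arises for $k>2$: the next level of the clustering needs centers that are common to all nodes, and these are not the centers that $v$ asked for. Lemma~\ref{lem:full} shows that $v$ nevertheless sees enough common centers for the edges it has left.

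The third idea removes the logarithms from the size. As in~\cite{BK16}, we orient the graph and partition the outgoing edges of each node, but we use parts of geometrically increasing size. Later parts admit geometrically smaller spanners, because they can use the preceding part to reach a sparser set of centers.

An adaptive adversary can learn the centers, so Section~\ref{sec:adaptive} uses a different construction with no secrets. It precomputes many interchangeable spares for every path in the spanner. As the spares for a path run out, the edges that rely on it are moved elsewhere at a proportional rate.

\subsection{Other Related Work}

Elkin~\cite{Elk11} obtained constant worst-case time for insertions only. Forster and Goranci~\cite{FG19} maintain $O(n^{1+1/k}\log n)$ edges in expected amortized time $O(k\log^2n)$ against an oblivious adversary.

Against an adaptive adversary, Bernstein et al.~\cite{BBG} obtain polylogarithmic stretch in polylogarithmic amortized time, and stretch $n^{o(1)}$ in worst-case time $n^{o(1)}$. Bhattacharya, Saranurak and Sukprasert~\cite{BSS22} maintain a $3$-spanner of size $O(n^{3/2})$ deterministically in worst-case time $O(\sqrt n\log n)$. Chuzhoy and Parter~\cite{CP25} give a deterministic algorithm with stretch $\operatorname{poly}(k)2^{O(1/\delta^6)}$, size $n^{1+O(1/k)}$ and worst-case time $n^{O(\delta)}$. For constant stretch, this time is polynomial in $n$.

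\section{Preliminaries}

The input $G=(V,E)$ is a simple undirected graph on $n$ nodes, initially without edges. We fix the integer $k\ge2$ and an integer error parameter $a\ge1$. Hidden constants and exponents of logarithms may depend on both, and $n$ is assumed to be large. We write $[x]=\{1,\dots,x\}$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$. We take union bounds over polynomially many such events without comment. To bound the stretch of a subgraph, it is enough to consider pairs of nodes that are adjacent in $G$.

We use a word RAM with $O(\log n)$-bit words that can draw a uniform integer from a given range in constant time. Arrays are initialized lazily at constant cost per access~\cite[Exercise 2.12]{AHU}. Our space usage is polynomial, and we do not optimize it.

Our algorithms \emph{request} edges and withdraw requests. We count the requests for each pair of nodes, and the output consists of the current edges with a positive count. Thus the output is always a subgraph.

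A \emph{packed list} is an array whose items occupy an initial segment of cells. An insertion appends an item, and a deletion fills the hole with the last item. A \emph{change} is an item leaving or entering a cell. Each operation touches at most two cells and causes at most three changes.

\begin{lemma}[Chernoff Bound]\label{lem:chernoff}
Let $Y$ be a sum of independent random variables in $[0,B]$. If $\E Y\le Z/2$, then $\Pr[Y\ge Z]\le e^{-Z/(6B)}$. If $\E Y\ge2Z$, then $\Pr[Y\le Z]\le e^{-Z/(6B)}$.
\end{lemma}

\begin{lemma}[Update Extension, {\cite[Lemma 2.5 and Appendix B]{BK16}}, after~\cite{ADK}]\label{lem:extend}
A dynamic $\alpha$-spanner algorithm for $4n^2$ updates yields one for arbitrarily many updates. The new algorithm runs two instances at a time and outputs the union of their spanners. It passes $O(1)$ updates to each instance per update, and these depend only on the input sequence. Every $n^2$ updates, it replaces an instance whose graph has become empty by a new one.
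\end{lemma}

Our instances take $O(n)$ time to initialize, which can be spread over the preceding $n^2$ updates. From now on we consider only sequences of $4n^2$ updates.

\section{Partial Spanners in Constant Time}

In this section we maintain a sparse subgraph that handles one class of edges, and that may miss each of them with small probability. The update sequence is fixed in advance. We begin with the scheduling subroutine.

\subsection{Scheduling the repair work}

Consider a collection of task queues. In \emph{round-robin order}, the nonempty queues wait in a line. A task is taken from the first queue, which then goes to the back of the line unless it is empty. A queue that becomes nonempty joins at the back.

\begin{lemma}[Few Nonempty Queues]\label{lem:rr}
For all constants $\delta,\rho>0$ there is a constant $R$ with the following property. In each round $t\le n^3$, let $Y_c(t)$ tasks arrive at queue $c$. Suppose that the sequences $(Y_c(t))_t$ for different $c$ are mutually independent, and that $\sum_c\E Y_c(t)\le\rho$ for all $t$. At the end of each round, remove $R$ tasks in round-robin order, or all tasks if there are fewer. Then w.o.p.\ at most $n^\delta$ queues are nonempty at any time.
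\end{lemma}

No independence between rounds is assumed, and $Y_c(t)$ may be arbitrarily large.

\begin{proof}
Put $J=\lfloor\frac\delta3\log_2n\rfloor$, $M_j=2^j\lceil n^{\delta/3}\rceil$, $\Gamma=2^{10/\delta}$ and $R=\lceil8\rho\Gamma\rceil$. Let $z(t)$ be the number of nonempty queues after round $t$, with $z(0)=0$. Since $M_J+R\le n^\delta$, it suffices to show that $z(t)\le M_J$ for all $t$.

Suppose $z(t)>M_J$. For $0\le j\le J$, let $t-\ell_j$ be the last round before $t$ with $z\le M_j$. Then $n^3\ge\ell_0\ge\dots\ge\ell_J\ge1$. As $\Gamma^J>n^3$, some $j<J$ has $\ell_j\le\Gamma\ell_{j+1}$. Set
\[
M=M_j,\qquad \ell=\ell_{j+1},\qquad Z=\max(M,R\ell/4),\qquad B=3Z/M .
\]
Let $Y_c$ count the arrivals at $c$ in the rounds $(t-\ell_j,t]$. We claim that
\begin{equation}\label{eq:rr}
\sum_c\min(Y_c,B)\ge Z .
\end{equation}
Call a queue \emph{old} if it was nonempty after round $t-\ell_j$. At most $M$ queues are old. If $Z=M$, then \eqref{eq:rr} holds because $z(t)>2M$.

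Otherwise $R\ell>4M$. The line has more than $2M$ queues at every removal in the last $\ell$ rounds. So exactly $R\ell$ tasks are removed in these rounds, and each queue supplies at most $\lceil R\ell/(2M)\rceil\le B$ of them. The old queues supply at most $MB=3R\ell/4$. The others supply at least $Z$ tasks, all of which arrived after round $t-\ell_j$. This proves~\eqref{eq:rr}.

Now fix $t,j,\ell_j,\ell$ with $\ell_j\le\Gamma\ell$. The left side of \eqref{eq:rr} has independent terms and expectation at most $\rho\Gamma\ell\le Z/2$. By Lemma~\ref{lem:chernoff}, \eqref{eq:rr} has probability at most $e^{-M/18}$. There are only polynomially many choices of the four values.
\end{proof}

\subsection{Maintaining a partial $(2k-1)$-spanner}

Let $q$ and $F$ be the smallest powers of two with $q\ge n^{1/k}$ and $F\ge n^{1/(2k)}$. Orient each edge from its smaller to its larger endpoint, and keep the outgoing edges of each node in a packed list, its \emph{out-list}.

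For $d\in\{q,2q,4q,\dots\}$ with $d<n$, \emph{class $d$} consists of the edges currently in cells $(d,2d]$ of the out-lists. It has at most $nd$ edges. A \emph{step} of class $d$ is an update that touches a cell in $(d/2,2d]$. Let $g=g(d)\ge2$ be the power of two with
\[
(d/q)^{1/(16k)}<g\le2(d/q)^{1/(16k)} .
\]

\begin{lemma}\label{lem:partial}
For every class $d$ there is an algorithm that maintains a subgraph $A$ of $G$ with the following properties:
\begin{itemize}
\item It works only during steps of class $d$, and takes $O(1)$ time per step.
\item With probability $1-O(n^{-a-1})$, we have $|A|=O(nq/g)$ at all times.
\item For each fixed time and each edge $\{u,v\}$ then in class $d$, we have $\dist_A(u,v)\le2k-1$ with probability $1-O(F^{-1/2})$.
\end{itemize}
\end{lemma}

We prove this lemma in the remainder of the section.

\subsubsection{Algorithm}

Fix a constant $0<\delta\le1/(4k)$, so that $n^\delta\le\sqrt F$. Set
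\[
p=\frac{g^3}q,\qquad \lambda=\frac1{gFp},\qquad h=\frac{2^{10}q}{g^2}.
\]
These are powers of two, and $h\ge\lambda\ge n^{1/(4k)}/32$.

The algorithm has levels $1,\dots,k-1$. The set $S_1$ contains each node with probability $32gF/d$. For $i\le k-2$, the set $S_{i+1}$ contains each node of $S_i$ with probability $p$, and $S_k=\emptyset$. At each level $i$, each node $v$ has a uniform \emph{color} $\chi_i(v)\in[F]$ and a uniform \emph{preference} $\pi_i(v)\in[F]$. All choices are independent and are drawn on first use.

\paragraph{Stations and anchors.}
Each level consists of \emph{stations}. A station $\sigma$ has an \emph{owner} $w\in V$, some number $N$ of \emph{slots}, and a \emph{pool} of some number $P$ of cells. A slot is empty or holds an edge $\{w,v\}$ of class $d$, and we call $v$ the \emph{receiver} of this edge. An edge occupies at most one slot per level. A pool cell is empty or holds an \emph{offer} $(c,f)$, where the node $c$ is called its \emph{center}. At level $i$, the intended meaning is that the edge $f$ begins a path of length at most $i$ from $w$ to $c$. Offers may be out of date.

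At level $1$, each node $w$ owns one station, with $N=d$ and $P=d/2$. Its slots are the cells $(d,2d]$ of the out-list of $w$. Its pool consists of the cells $(d/2,d]$, where an edge $f=\{w,c\}$ is read as the offer $(c,f)$. Stations of higher levels are defined below.

Each offer in a pool is \emph{marked} with probability $16gF/P$. At level $1$ it is marked exactly if its center is in $S_1$. At higher levels we toss a new coin whenever an offer enters a pool cell. We request the edge of every marked offer. The centers of the marked offers in the pool of $\sigma$ form the set $X(\sigma)$ of \emph{anchors}.

\paragraph{Labels.}
A station of level $i$ has $gF$ \emph{groups}, indexed by a color and a number in $[g]$. Each group is either \emph{vacant} or is assigned an anchor of its color. No anchor is assigned to two groups of the station. A new anchor takes a vacant group of its color, if there is one. When an assigned anchor leaves $X(\sigma)$, its group takes an unassigned anchor of the same color, if there is one. These choices follow a fixed rule that ignores the contents of the groups. Thus a change of $X(\sigma)$ affects at most one group, and a group is vacant only if fewer than $g$ anchors have its color.

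When an edge with receiver $v$ enters a slot, it draws a new uniform number in $[g]$ and joins the group with that number and color $\pi_i(v)$. It stays there until it leaves the slot. On joining, it copies the group's anchor as its \emph{label}. If the group is vacant, the edge gets no label and is called \emph{blank}. We request all blank edges.

Each group keeps its edges in a line, with new edges at the back. A \emph{refresh} makes the first edge copy its label again, and moves that edge to the back.

\paragraph{Passing on offers.}
There is a \emph{register} $(\sigma,c,y)$, initially empty, for every station $\sigma$ of level $i$, every $c\in S_{i+1}$ and every slot $y$ of $\sigma$. \emph{Synchronizing} this register sets it to the offer $(c,e)$ if $c\in X(\sigma)$ and $y$ holds an edge $e$, and empties it otherwise. For as long as the register contains $(c,e)$, the receiver of $e$ \emph{holds} this offer.

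\paragraph{The receiver's side.}
Consider a node $v$ and the labeled edges that it receives at level $i$. A change of label is treated as a deletion followed by an insertion. If $i=k-1$, then $v$ keeps a packed list of edges for each label and requests the first edge of each list, its \emph{representative}. All these edges are \emph{settled}.

If $i<k-1$, the edges pass through stages $s=16k+1,16k,\dots,0$. Stage $s$ has threshold $W=g^s$ and maintains the following.
\begin{enumerate}
\item Its input edges are kept in one packed list per label. Edges beyond the first $W$ cells of such a list are \emph{settled}. The edge in cell $W+1$ is their \emph{representative}, and we request it.
\item The unsettled input edges are also kept in a single packed list $L_s(v)$. The edges in its first $hW$ cells form the input of stage $s-1$. If $s=0$, we request them instead.
\item The offers that $v$ holds from level $i$ are kept in one packed list per center. The offers in the first $gW$ cells of these lists are also kept in a single packed list $M_s(v)$.
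\item For each $N=2^rhW<n$ with integer $r\ge0$, the node $v$ owns a station of level $i+1$ with
\[
P=\frac N{64\lambda}=2^r\cdot16g^2FW .
\]
Its slots are the cells $(N,2N]$ of $L_s(v)$, and its pool consists of the cells $(P,2P]$ of $M_s(v)$.
\end{enumerate}
Every edge in a slot of level $i$ is therefore requested, or settled, or in a slot of level $i+1$.

\paragraph{Tasks.}
Everything above is updated immediately, except for refreshes and synchronizations. These are performed by \emph{tasks}. At each level $i$, each center $c$ has a task queue, which is filled by three rules.
\begin{enumerate}
\item[(T1)] When $c$ enters or leaves $X(\sigma)$, append $2pN$ \emph{refresh tasks} for the affected group. If no group is affected, append the same number of dummy refresh tasks.
\item[(T2)] If in addition $c\in S_{i+1}$, append $N$ tasks that synchronize the registers $(\sigma,c,y)$.
\item[(T3)] When a slot $y$ of $\sigma$ changes and $c\in X(\sigma)\cap S_{i+1}$, append a task that synchronizes $(\sigma,c,y)$.
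\end{enumerate}
A batch from (T1) or (T2) is stored as one record with a counter.

The steps are divided into \emph{blocks} of $\lambda$ steps. The first block starts at an arbitrary fixed step among the first $\lambda$. In each step we process the levels in increasing order. Level $i$ first handles its pool changes and then its slot changes. If the step starts a block, it next fetches $R_i$ tasks in round-robin order, for a constant $R_i$ chosen below. A fetched synchronization is executed at once. A fetched refresh task performs one refresh in every step of the block, and it lasts for the whole block even if it has nothing to do. The tasks from one application of (T1) thus perform $2pN\lambda=2N/(gF)$ refreshes.

Let $D_i$ be the set of centers with a waiting or running task at level $i$. We call them \emph{dirty}.

\subsubsection{Analysis}

All statements about the state of the algorithm refer to the ends of steps. The \emph{randomness of level $i$} consists of its marks, colors, preferences and group numbers, together with the coins that select $S_{i+1}$ from $S_i$. The entire history of the slots and pools of level $i$ is determined by the randomness of lower levels. When analyzing level $i$, we condition on that history and on the randomness behind it.

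The receiver's side has $O(1)$ stages, so it turns each change of a labeled edge or of a register into $O(1)$ changes. Induction on $i$ gives the following deterministic bounds, with constants that depend on $R_1,\dots,R_{i-1}$ but not on $R_i$:
\begin{quote}
Level $i$ has $O(1)$ slot changes per step. Level $1$ has $O(1)$ pool changes per step. A level $i\ge2$ has $O(1)$ pool changes in the first step of a block, and none in other steps.
\end{quote}

\begin{lemma}\label{lem:loads}
The constants $R_i$ can be chosen so that w.o.p., at all times:
\begin{enumerate}
\item[(a)] every group of a station with $N$ slots has at most $2N/(gF)$ edges;
\item[(b)] every pool has at most $32gF$ marked offers, and every station with a full pool has at least $4gF$ anchors;
\item[(c)] $|D_i|\le n^\delta$ for all $i$.
\end{enumerate}
Moreover, there is a constant $C$ such that with probability $1-O(n^{-a-1})$, at all times:
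\begin{enumerate}
\item[(d)] $|X(\sigma)\cap S_{i+1}|\le C$ for every station $\sigma$ of every level $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The edges of a station have distinct receivers, so they choose their groups independently and uniformly. Since $N/(gF)\ge\lambda$, Lemma~\ref{lem:chernoff} applies.

(b) The marks within a pool are independent, and their expected number is at most $16gF$. This gives the first claim. Let $\kappa=16gF/P$, and suppose that a center occurs $x$ times in the pool. Then $\kappa x\le1$, because $x\le1$ at level $1$, while $x\le gW\le1/\kappa$ at higher levels. The center is an anchor with probability $1-(1-\kappa)^x\ge\kappa x/2$, independently of other centers. A full pool therefore yields at least $8gF$ anchors in expectation, and Lemma~\ref{lem:chernoff} applies again.

(c) The arrivals at the queue of $c$ depend only on the marks of offers with center $c$ and on whether $c\in S_{i+1}$. Hence they are independent for different centers. A pool change concerns a marked offer with probability $16gF/P$. So the expected number of tasks it creates is at most
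\[
\frac{16gF}P\,(2pN+pN)=\frac{48N}{\lambda P}.
\]
This is $O(1/\lambda)$ at level $1$ and $O(1)$ at higher levels. A slot change creates at most $16gFp=16/\lambda$ tasks in expectation. By the bounds above, the expected number of arrivals between consecutive fetches is at most a constant that does not depend on $R_i$. Choose $R_i$ by Lemma~\ref{lem:rr} with exponent $\delta/2$. Then w.o.p.\ $|D_i|\le n^{\delta/2}+R_i\le n^\delta$.

(d) The quantity is a sum of independent indicators with expectation at most $16/\lambda$. It exceeds $C$ with probability at most $(16/\lambda)^C$. Take $C$ large enough for a union bound over stations and steps.
\end{proof}

This gives the time bound. We keep a counter of marked offers for each pair $(\sigma,c)$. We also keep linked lists for $X(\sigma)\cap S_{i+1}$ and, for each station and color, for the unassigned anchors and the vacant groups. Groups that have never had an anchor are represented by a counter. The station of a cell is found with a table of logarithms of size $O(n)$, shared by all classes. Every operation now takes constant time, except for (T3), which takes constant time as long as (d) holds. If (d) fails, the algorithm halts. This has probability $O(n^{-a-1})$, so below we may analyze the algorithm that never halts.

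Next we show that all outdated information concerns dirty centers.

\begin{lemma}\label{lem:clean}
Suppose that Lemma~\ref{lem:loads}(a) has held so far. Then at every level $i$:
\begin{enumerate}
\item[(a)] If an edge has a label $c\notin D_i$, then $c$ is the current anchor of its group.
\item[(b)] If an edge is blank, then its group is vacant or has a color in $\chi_i(D_i)$.
\item[(c)] If $c\in S_{i+1}\setminus D_i$, then no register $(\sigma,c,y)$ would be changed by synchronizing it.
\end{enumerate}
\end{lemma}

\begin{proof}
Once a batch from (T1) is finished, every edge that was in the group when the batch was created has been refreshed or has left the group.

If (a) fails, then $c$ left $X(\sigma)$ after the edge last copied its label. The resulting batch is finished because $c\notin D_i$. So the edge has copied its label again, a contradiction. For (b), suppose that the group is not vacant. Then a new anchor of its color took the group after the edge last copied its label. The resulting batch cannot be finished, so that center is dirty. For (c), every event that changes the correct content of $(\sigma,c,y)$ appends a task for this register to the queue of $c$.
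\end{proof}

The next lemma is the main step of the analysis. The slots of a station at level $i+1$ are filled according to the centers of color $\pi_i(v)$, whereas its pool is filled according to the centers in $S_{i+1}$. We compare both to the same quantity.

\begin{lemma}\label{lem:full}
W.o.p., every station with an occupied slot has a full pool.
\end{lemma}

\begin{proof}
At level $1$ this holds because out-lists are packed. Fix a time and a station of level $i+1$ with owner $v$, stage $s$ and parameters $W,N,P$. We show that $|M_s(v)|\ge2P$ or $|L_s(v)|\le N$.

Condition on the levels below $i$ and on the marks of level $i$. This fixes the history of all anchor sets of level $i$. Let $m_c$ be the number of edges of level $i$ with receiver $v$ whose station has $c$ as an anchor, and put
\[
\Phi=\sum_c\min(m_c,gW).
\]

\emph{Case 1: $\Phi\ge gFN/8$.} The part of this sum over $c\in S_{i+1}$ has expectation $p\Phi\ge N/(8\lambda)=8P$. Its terms are independent and at most $gW\le P/F$, so w.o.p.\ it is at least $4P$. Dirty centers contribute at most $n^\delta gW\le P$. For each $c\in S_{i+1}\setminus D_i$, the node $v$ holds exactly $m_c$ offers with center $c$, by Lemma~\ref{lem:clean}(c). Hence $|M_s(v)|\ge3P$.

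\emph{Case 2: $\Phi<gFN/8$.} Condition on $j=\pi_i(v)$. All labels received by $v$ have color $j$. Let $\Phi_j$ be the part of the sum over centers of color $j$. Its expectation is below $gN/8$, its terms are at most $gW$, and $N/W\ge h$. So w.o.p.\ $\Phi_j\le gN/4$. Condition on colors for which this holds. The assignment of anchors to groups is now fixed, while the group numbers of the edges are still independent and uniform.

Call a center of color $j$ \emph{heavy} if $m_c>gW$, and \emph{light} otherwise. The list $L_s(v)$ has at most $W$ edges with any one label. We count its edges in three parts.
\begin{itemize}
\item Edges with a heavy label number at most $W\cdot\Phi_j/(gW)\le N/4$.
\item Edges with a dirty label number at most $Wn^\delta\le N/4$.
\item By Lemma~\ref{lem:clean}(a), each remaining edge lies in a group whose current anchor is light. For an edge received by $v$ from station $\sigma$, the probability of lying in such a group is at most the number of light anchors of $\sigma$ divided by $g$. These events are independent, and their probabilities sum to at most $\sum_{c\text{ light}}m_c/g\le\Phi_j/g\le N/4$. W.o.p.\ at most $N/2$ of them occur.
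\end{itemize}
Hence $|L_s(v)|\le N$.
\end{proof}

\begin{lemma}\label{lem:size}
W.o.p., $|A|=O(nq/g)$ at all times.
\end{lemma}

\begin{proof}
We use $(g/2)^{16k}\le d/q<g^{16k}$ and go through the kinds of requests.

\emph{Marked offers.} Each node owns $O(\log n)$ stations. By Lemma~\ref{lem:loads}(b) there are $O(ngF\log n)=O(nq/g)$ marked offers.

\emph{Receivers at levels below $k-1$.} The first stage has at most $nd/g^{16k+1}\le nq/g$ representatives in total. Each later stage $s$ has at most $hg^{s+1}$ input edges per node, and hence at most $hg=O(q/g)$ representatives per node. The last stage requests at most $h$ further edges per node.

\emph{Receivers at level $k-1$.} The labels received by $v$ are nodes of $S_{k-1}$ with color $\pi_{k-1}(v)$. Since $n\le q^k$, the expected number of such nodes is
\[
n\cdot\frac{32gF}d\cdot\frac{p^{k-2}}F\le\frac{32\,q\,g^{3k-5}}{d/q}=O(q/g).
\]
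By Lemma~\ref{lem:chernoff}, their number is $O(q/g)$ w.o.p.

\emph{Blank edges.} Call a color \emph{scarce} at a station if fewer than $g$ anchors have it. A station with an occupied slot has at least $4gF$ anchors, by Lemmas~\ref{lem:full} and~\ref{lem:loads}(b). The colors of a level are independent of its anchor sets. Among $4gF$ given anchors, a given color occurs fewer than $g$ times with probability at most $\exp(-(3/4)^2\cdot4g/2)\le e^{-g}$.

Suppose first that $g\ge\log^2n$. Then w.o.p.\ no station with an occupied slot ever has a scarce color. Pool changes are handled first in each step, so an edge always copies its label from the assignment as it stands at the end of that step. Hence no edge is blank.

Now suppose that $g<\log^2n$. Changing the color of one anchor changes the number of scarce colors by at most one. We apply McDiarmid's inequality to $4gF$ of the anchors. It shows that at most $Fe^{-g}+F^{3/4}$ colors are scarce, except with probability $\exp(-\sqrt F/(2g))$. Each color accounts for at most $2N/F$ edges of the station. By Lemma~\ref{lem:clean}(b), the station therefore has at most
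\[
\bigl(Fe^{-g}+F^{3/4}+n^\delta\bigr)\cdot2N/F=O\bigl(N(e^{-g}+F^{-1/4})\bigr)
\]
blank edges. The values $N$ of the occupied stations in a packed list sum to at most twice its length, and so to $O(nd)$ overall. The number of blank edges is thus $O(nq\,g^{16k}(e^{-g}+F^{-1/4}))=O(nq/g)$.
\end{proof}

Finally, say that a node $v$ is \emph{at risk at level $i$} if $\pi_i(v)\in\chi_i(D_1\cup\dots\cup D_i)$.

\begin{lemma}\label{lem:stretch}
At a fixed time, a fixed node is at risk at level $i$ with probability $O(F^{-1/2})$. If Lemma~\ref{lem:loads}(a) has held so far and neither endpoint of an edge of class $d$ is at risk at any level, then these endpoints have distance at most $2k-1$ in $A$.
\end{lemma}

\begin{proof}
The arrival times and durations of the tasks at level $i$ are determined by the lower levels, the marks and $S_{i+1}$. So $\pi_i(v)$ is independent of $(\chi_i,D_1,\dots,D_i)$. By Lemma~\ref{lem:loads}(c), the probability of being at risk is $O(n^\delta/F)=O(F^{-1/2})$.

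For the second claim, we may assume that the edge $\{w,v\}$ is not requested. Then it is settled at some level $i\le k-1$, say with receiver $v$ and label $c$. Its representative $\{w',v\}$ is in $A$ and also has label $c$. Since $\chi_i(c)=\pi_i(v)$ and $v$ is not at risk, $c\notin D_1\cup\dots\cup D_i$.

We show by induction on $j\le i$ that if a station of level $j$ has anchor $c$, then its owner $u$ satisfies $\dist_A(u,c)\le j$. The pool of this station contains a marked offer $(c,f)$, and $f$ is requested. If $j=1$, then $f=\{u,c\}$ is an edge of $G$. If $j>1$, then by Lemma~\ref{lem:clean}(c), $f=\{u',u\}$ currently occupies a slot in a station of level $j-1$ that has owner $u'$ and anchor $c$. Slots hold only current edges, so $f\in A$, and the induction hypothesis applies to $u'$.

By Lemma~\ref{lem:clean}(a), the stations of $\{w,v\}$ and $\{w',v\}$ both have anchor $c$. Therefore
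\[
\dist_A(w,v)\le\dist_A(w,c)+\dist_A(c,w')+1\le2i+1\le2k-1 .\qedhere
\]
\end{proof}

Together with the time bound, Lemmas~\ref{lem:size} and~\ref{lem:stretch} prove Lemma~\ref{lem:partial}.

\section{Combining Partial Spanners for Optimal Bounds}

A constant number of copies now suffices to span every edge.

\begin{theorem}\label{thm:main}
For all constants $k\ge2$ and $a\ge1$, a subgraph $H$ of a fully dynamic graph can be maintained in $O(1)$ worst-case time per update, after $O(n)$ initialization time, with the following guarantee against an oblivious adversary. After any given update, with probability at least $1-n^{-a}$, $H$ is a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges.
\end{theorem}

\begin{proof}
Request the first $q$ edges of every out-list, and run $L=4k(a+5)$ independent copies of the algorithm of Lemma~\ref{lem:partial} for every class. An update touches at most two cells of one out-list, so it is a step for at most four classes. It therefore takes $O(1)$ time.

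With probability $1-O(n^{-a-1}\log n)$, the size is always at most
\[
nq+L\sum_dO\Bigl(\frac{nq}{g(d)}\Bigr)=O\Bigl(nq\sum_{\ell\ge0}2^{-\ell/(16k)}\Bigr)=O(n^{1+1/k}).
\]
At a given time, the class of an edge is determined by the update sequence. All copies for this class fail to span the edge with probability $O(F^{-L/2})=O(n^{-a-5})$. There are $O(n^4)$ pairs of a time and an edge. A union bound and Lemma~\ref{lem:extend} finish the proof.
\end{proof}

The algorithm of~\cite{BFH21} never outputs an incorrect spanner. We can match this guarantee, because the rare failures of our algorithm can be detected in time.

\begin{theorem}\label{thm:lv}
For all constants $k\ge2$ and $a\ge1$, there is a fully dynamic algorithm whose output is always a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. Against an oblivious adversary, it processes any given update in $O(1)$ time with probability at least $1-n^{-a}$.
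\end{theorem}

\begin{proof}
Let $b=8k(a+5)$. We use the previous construction with $L=6kb$ copies and $\delta=1/(10kb)$. The $j$-th copies of all classes share their preferences, which are drawn during initialization. This is harmless, since the analysis needs no independence between classes. We also build a table with $O(n)$ nonzero entries. For a level $i$, a set of $b$ copies and a $b$-tuple of colors, it tells whether some node has these preferences at level $i$ in these copies.

Fix a class, and divide its steps into \emph{windows} of $\nu=\lfloor\sqrt\lambda\rfloor$ steps. Copy $j$ starts its first block at step $j\nu$, so at most one copy starts a block in any window. A copy is \emph{busy} in a window if it appends a task during that window. We run three tests.
\begin{enumerate}
\item Check the size bound and parts (a), (c) and (d) of Lemma~\ref{lem:loads}, using counters.
\item Check that at most $b$ copies have been busy in the current window.
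\item During each window, scan the sets $D_i$ of all copies. We store them as linked lists in order of arrival and stop at the first center that arrived during the window. The resulting set $D_i'$ contains every center that stays in $D_i$ throughout the window, and only centers that were in $D_i$ at its start. Check that, with $D_i'$ in place of $D_i$, no node is at risk at one level in $b$ copies.
\end{enumerate}
The third test needs $O(n^{\delta b})=O(\nu)$ table lookups, so it can be spread over the window at constant cost per step. If a test fails, we recompute the greedy spanner~\cite{ADD} after this and every later update, until Lemma~\ref{lem:extend} retires the instance.

Suppose that no test has failed. At most $2b$ copies have been busy in the current or the previous window. In all other copies $D_i\subseteq D_i'$, where $D_i'$ comes from the previous window (and is empty if there is none). So each node is at risk at each level in fewer than $3b$ copies. Since $L>2(k-1)\cdot3b$, every edge of the class has a copy in which neither endpoint is at risk at any level. By Lemma~\ref{lem:stretch}, the edge is spanned.

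It remains to bound the probability that a test fails. For the first test it is $O(n^{-a-1}\log n)$. By Lemma~\ref{lem:stretch} and the independence of the copies, the third test fails in a given window with probability $O(nF^{-b/2})$.

For the second test, consider a copy that starts no block in the window. It has no pool changes above level $1$. Each of its $O(\nu)$ other changes appends a task with probability $O(1/\lambda)$: the probability is at most $32gF/d$ for a pool change and at most $16/\lambda$ for a slot change. So this copy is busy with probability $O(\lambda^{-1/2})$, and the test fails with probability $O(\lambda^{-b/2})$. A union bound over the $O(n^2)$ windows completes the proof.
\end{proof}

\section{Larger Stretch against an Adaptive Adversary}\label{sec:adaptive}

We now allow each update to depend on the entire current state of the algorithm. Let $\alpha=(4^k-1)/3$. We first construct a partial spanner that supports deletions only.

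\begin{lemma}\label{lem:dec}
Given $m\le4n^2$ edges on $V$, possibly parallel, one can build in time $\tilde O(m)$ a structure that then processes deletions deterministically. It maintains a subgraph $A$ of the remaining edges and a shrinking set of \emph{covered} edges, with the following properties:
\begin{itemize}
\item $\dist_A(u,v)\le\alpha$ for every covered edge $\{u,v\}$.
\item $|A|=\tilde O(n^{1+1/k})$.
\item A deletion takes $\polylog n$ worst-case time, which includes listing the edges that cease to be covered.
\item With probability at least $1/2$, at least half of the edges are covered initially.
\end{itemize}
\end{lemma}

The construction combines pairs of walks so that their endpoints agree in more and more digits. Similar hierarchies appear in expander routing~\cite{GKS17} and in short cycle decompositions~\cite{LSY19}. For $k=2$ it is related to the bucket construction of~\cite{GP17,BSS22}.

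\subsection{Algorithm}

Identify the nodes with distinct strings in $[q]^k$, and orient the edges arbitrarily. Put $\Lambda=\lceil\log^2n\rceil$ and $T=\lfloor m/(nq\Lambda^{c_0})\rfloor$, where $c_0=c_0(k)$ is a large constant. If $T<\Lambda$, we keep all edges in $A$. So assume $T\ge\Lambda$.

For $0\le i<k$, an \emph{$i$-pair} is an ordered pair $(v,u)$ of nodes, possibly equal, that agree in their first $i$ digits. Its \emph{type} consists of $i$, the node $v$, and digit $i+1$ of $u$. There are at most $knq$ types, and a type of level $k-1$ determines its pair. The type of a walk is the type of its pair of endpoints. We will build a list $K(\tau)$ of walks for each type $\tau$. We call $\tau$ \emph{large} if $|K(\tau)|\ge T$, and \emph{small} otherwise.

\paragraph{Runs.}
An \emph{$i$-run} from an edge $e=(v,u)$ starts with the walk $x_0=e$. For $j=0,\dots,i-1$, let $\tau$ be the level-$j$ type of $x_j$. If $\tau$ is small, the run aborts. Otherwise it draws a uniform $y\in K(\tau)$, and $x_{j+1}$ is the reversal of $y$ followed by $x_j$. Thus $x_j$ has length $2^j$, it ends in $u$, and its endpoints form a $j$-pair.

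For $i=0,\dots,k-1$ in turn, we perform one $i$-run from every edge. The results form the lists $K(\tau)$ of level $i$.

\paragraph{Gates and spares.}
Each large type $\tau$ gets $\lfloor|K(\tau)|/T\rfloor$ \emph{gates}. Each gate independently draws a uniform walk from $K(\tau)$, and the last node of this walk is its \emph{hub}.

For every edge $e$ and every level $i$ we now perform a second, independent $i$-run. If it produces a walk from $v_i$ to $u$, we compute an \emph{itinerary} for this walk. For $j=i,\dots,k-1$, consider the type of the $j$-pair $(v_j,u)$. If it is small, the itinerary aborts. Otherwise the itinerary visits a uniform gate $\gamma_j$ of this type, and $v_{j+1}$ is the hub of $\gamma_j$.

If $\gamma_i$ exists, the walk is a \emph{spare} of level $i$ with \emph{home} $\gamma_i$. The spare \emph{depends} on the later gates of its itinerary, and it is \emph{defective} if its itinerary aborts. We then check the following conditions, and cover no edge if one of them fails.
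\begin{enumerate}
\item[(G1)] Every gate is the home of at least $T/4$ spares.
\item[(G2)] At most $8kT(\Lambda+2)^k$ spares depend on any gate.
\item[(G3)] Every edge lies on at most $k(\Lambda+2)^k$ spares.
\end{enumerate}

\paragraph{Deletions.}
We \emph{kill} all defective spares at the start. When an edge is deleted, we kill the living spares that contain it. Whenever a spare is killed, its home also kills $\Delta=32k(\Lambda+2)^k$ of the living spares that depend on that gate, or all of them if there are fewer.

Each gate that is the home of a living spare puts one such spare into $A$. An edge is covered if its own spare of level $0$ exists and is alive.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
\emph{Time and size.} With search trees indexed by types, the construction takes $\tilde O(m)$ time. A spare depends only on gates of higher levels, so one kill leads to at most $k\Delta^k$ kills in total. By (G3), a deletion takes polylogarithmic time. There are at most $km/T=\tilde O(nq)$ gates, and each contributes fewer than $2^k$ edges to $A$.

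\emph{Stretch.} By (G1), (G2) and the choice of $\Delta$, no living spare depends on a gate that has lost all of its own spares. So every gate on the itinerary of a living spare has a spare in $A$.

Let $\alpha_{k-1}=2^{k-1}$ and $\alpha_j=2^j+2\alpha_{j+1}$. We show by downward induction on $j$ that $\dist_A(v,u)\le\alpha_j$ whenever $(v,u)$ is the $j$-pair on the itinerary of a living spare. Let $\gamma$ be the gate visited there. Its spare in $A$ is a walk of length $2^j$ from $v$ to some node $c$, where $(v,c)$ has the same type as $(v,u)$. If $j=k-1$, then $c=u$. Otherwise let $z$ be the hub of $\gamma$. The itineraries of the two living spares continue with $(z,u)$ and $(z,c)$, so
\[
\dist_A(v,u)\le2^j+\dist_A(c,z)+\dist_A(z,u)\le\alpha_j .
\]
A covered edge thus has stretch at most $\alpha_0=\sum_{j=0}^{k-1}4^j=\alpha$.

\emph{Success probability.} For a type $\tau$ of level $j$, condition on the lists of lower levels. Let $\mu(\tau)$ be the expected number of results of type $\tau$ when one $j$-run is made from every edge. Then $|K(\tau)|$ is a sum of independent indicators with expectation $\mu(\tau)$. Since $T\ge\Lambda$, Lemma~\ref{lem:chernoff} gives w.o.p.
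\begin{equation}\label{eq:mu}
\mu(\tau)/2\le|K(\tau)|\le2\mu(\tau)\ \text{ for large }\tau,\qquad\mu(\tau)\le2T\ \text{ for small }\tau .
\end{equation}

Consider any of the $2k$ batches of runs. By \eqref{eq:mu} for the lower levels, a fixed walk in a list is drawn at most twice in expectation, and so w.o.p.\ at most $\Lambda$ times. Hence an edge that lies on $x$ listed walks of levels below $i$ lies on at most $1+\Lambda x$ results of a batch of $i$-runs. Induction on $i$ gives (G3).

Now condition on all lists, and assume \eqref{eq:mu}. Moving to the hub of a gate has the same distribution as one move of a run. So the sequence of pairs produced by a second run and its itinerary is distributed like that of a $(k-1)$-run from the same edge. This has two consequences. First, the expected number of aborted second runs and itineraries is at most $k\cdot knq\cdot2T$. Second, for a gate of type $\tau$ and level $\ell\ge i$, the expected number of level-$i$ spares that visit it is
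\[
\frac{\mu(\tau)}{\lfloor|K(\tau)|/T\rfloor}\in[T/2,\,4T].
\]
For $\ell=i$ these visits are independent, which gives (G1) w.o.p.

For (G2), fix $i$ and put $B_j=8T(\Lambda+2)^{j-i}$. We show by induction on $\ell\ge i$ that w.o.p.\ at most $B_\ell$ spares of level $i$ visit any gate $\gamma$ of level $\ell$. For $i\le j\le\ell$, let $Z_j$ be the expected number of such visitors, conditioned on the second $i$-runs and on their itineraries up to the choice of the gates of level $j$. The hubs of level $j$ and above are not revealed.

The variable $Z_i$ is a sum of independent terms in $[0,1]$ with expectation at most $4T$, so w.o.p.\ $Z_i\le B_i$. For $j<\ell$, given the information defining $Z_j$, the variable $Z_{j+1}$ has expectation $Z_j$. It is a sum of independent terms, one for each gate of level $j$, determined by that gate's hub and by the next choices of its visitors. Each term is at most the number of visitors of that gate, which is at most $B_j$ by induction. Lemma~\ref{lem:chernoff} gives $Z_{j+1}\le2Z_j+\Lambda B_j\le B_{j+1}$ w.o.p. Since $Z_\ell$ is the actual number of visitors of $\gamma$, this completes the induction. Summing over $i$ gives (G2).

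Finally, each abort accounts for at most $k\Delta^k$ initially uncovered edges. For large $c_0$ we have $k\Delta^k\cdot2k^2nqT\le m/10$. By Markov's inequality, at least half of the edges are covered with probability at least $4/5-o(1)$.
\end{proof}

To handle insertions we rebuild in the background, in the manner of Overmars and van Leeuwen~\cite{OvL81}. An edge that ceases to be covered is treated like a new edge.

\begin{theorem}\label{thm:adaptive}
For every constant $k\ge2$, a $\frac{4^k-1}3$-spanner of a fully dynamic graph can be maintained in $\polylog n$ worst-case update time. The stretch and time bounds always hold. Against an adaptive adversary, the size after any given update is $\tilde O(n^{1+1/k})$ with overwhelming probability.
\end{theorem}

\begin{proof}
Given a set of edges, apply Lemma~\ref{lem:dec} up to $\Lambda$ times, each time to the edges not yet covered. W.o.p.\ no edge is left. Any edges that are left are kept in the subgraph until they are deleted. The combined structure covers all edges initially, and has size $\tilde O(n^{1+1/k})$ w.o.p. Its time bounds are those of the lemma up to a factor $\Lambda$. It \emph{releases} an undeleted edge when that edge ceases to be covered.

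Regard each insertion as creating a new edge. Let $I_t$ be the set of edges that are inserted, or released by any structure, during update $t$. We request these edges until update $t+1$ is finished.

For every dyadic interval $J$ of $2^j$ updates, we set up a combined structure for $\bigcup_{t\in J}I_t$ during the $2^j$ updates that follow $J$. We first build it. We then feed it all deletions since the start of $J$, at a rate of $O(1)$ per update, and keep it current once it has caught up. Finally we request its edges. After these $2^j$ updates the structure is \emph{active}. It remains active until the structure of the parent interval of $J$ becomes active. Its requests are then withdrawn over the next $2^j$ updates.

At any time there are $O(1)$ structures for each $j$, and each processes $O(1)$ deletions per update. The bound on the time per deletion does not depend on the number of edges in a structure. Hence $|I_t|\le\polylog n$. A structure for $2^j$ updates therefore has $\tilde O(2^j)$ edges, and building or removing it costs $\polylog n$ per update. This proves the time bound.

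The input of each structure is fixed before its random bits are drawn, and its construction ignores later updates. So the size bound holds w.o.p.\ for all structures, whatever the adversary does.

For the stretch, let $e$ be an edge present after update $t$, and let $t'\le t$ be the last time with $e\in I_{t'}$. If $t'=t$, then $e$ is requested. Otherwise some interval $J$ containing $t'$ has an active structure, and this structure covered $e$ initially. It has not released $e$, since that would have happened after $t'$. So $e$ is still covered. Lemma~\ref{lem:extend} completes the proof.
\end{proof}

\begin{thebibliography}{BBG+22}
\small
\bibitem[ADD+93]{ADD} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9, 1993.
\bibitem[ADK+16]{ADK} I. Abraham, D. Durfee, I. Koutis, S. Krinninger and R. Peng. On fully dynamic graph sparsifiers. FOCS 2016.
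\bibitem[AFI06]{AFI06} G. Ausiello, P. G. Franciosa and G. F. Italiano. Small stretch spanners on dynamic graphs. \emph{J. Graph Algorithms Appl.} 10, 2006.
\bibitem[AHU74]{AHU} A. V. Aho, J. E. Hopcroft and J. D. Ullman. \emph{The Design and Analysis of Computer Algorithms}. Addison-Wesley, 1974.
\bibitem[BBG+22]{BBG} A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford and H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. ICALP 2022. arXiv:2004.08432.
\bibitem[BFH21]{BFH21} A. Bernstein, S. Forster and M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. \emph{ACM Trans. Algorithms} 17, 2021. arXiv:1810.10932.
\bibitem[BK16]{BK16} G. Bodwin and S. Krinninger. Fully dynamic spanners with worst-case update time. ESA 2016. arXiv:1606.07864.
\bibitem[BKS12]{BKS12} S. Baswana, S. Khurana and S. Sarkar. Fully dynamic randomized algorithms for graph spanners. \emph{ACM Trans. Algorithms} 8, 2012.
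\bibitem[BS07]{BS07} S. Baswana and S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Struct. Algorithms} 30, 2007.
\bibitem[BSS22]{BSS22} S. Bhattacharya, T. Saranurak and P. Sukprasert. Simple dynamic spanners with near-optimal recourse against an adaptive adversary. ESA 2022. arXiv:2207.04954.
\bibitem[CP25]{CP25} J. Chuzhoy and M. Parter. Fully dynamic algorithms for graph spanners via low-diameter router decomposition. SODA 2025. arXiv:2601.20718.
\bibitem[Elk11]{Elk11} M. Elkin. Streaming and fully dynamic centralized algorithms for constructing and maintaining sparse spanners. \emph{ACM Trans. Algorithms} 7, 2011.
\bibitem[FG19]{FG19} S. Forster and G. Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. STOC 2019.
\bibitem[GKS17]{GKS17} M. Ghaffari, F. Kuhn and H.-H. Su. Distributed MST and routing in almost mixing time. PODC 2017.
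\bibitem[GP17]{GP17} O. Grossman and M. Parter. Improved deterministic distributed construction of spanners. DISC 2017.
\bibitem[LSY19]{LSY19} Y. P. Liu, S. Sachdeva and Z. Yu. Short cycles via low-diameter decompositions. SODA 2019.
\bibitem[OvL81]{OvL81} M. H. Overmars and J. van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. \emph{Inform. Process. Lett.} 12, 1981.
\bibitem[PS89]{PS89} D. Peleg and A. A. Sch\"affer. Graph spanners. \emph{J. Graph Theory} 13, 1989.
\bibitem[Wen91]{Wen91} R. Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s. \emph{J. Combin. Theory Ser. B} 52, 1991.
\end{thebibliography}

\end{document}
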